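\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{mainthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{claim}[lem]{Claim}
\numberwithin{equation}{section}
\def\P{\mathbb P}\def\E{\mathbb E}\def\Z{\mathbb Z}\def\R{\mathbb R}
\def\cI{\mathcal I}\def\cR{\mathcal R}\def\cE{\mathcal E}\def\cQ{\mathcal Q}
\def\cD{\mathcal D}\def\sP{\mathsf P}\def\La{\Lambda}\def\eps{\epsilon}

\title{Brownian cycles in the interchange process in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The interchange process on $\Z^d$, run for a time $\beta$, produces a random permutation of the lattice. We prove that for every $d\ge3$ and every large $\beta$, the cycle of the origin, conditioned to be infinite, converges under diffusive scaling to a non-degenerate Brownian motion. This was known only for $d\ge5$, where a random walk can avoid its own past.

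In dimensions three and four the cycle meets its past on every scale, and we account for these meetings exactly. Once the finite cycles are revealed, the hitting probabilities of the remaining cycles are those of a Markov chain whose drift is created by the finite cycles. We control this drift with a capacity estimate and then homogenize the chain.
\end{abstract}

\maketitle

\section{Introduction}

Attach an independent Poisson clock of rate one to each edge of $\Z^d$, put a labelled particle on each vertex, and exchange the particles at the ends of an edge whenever it rings. The positions at time $\beta$ define a random permutation $\pi=\pi_\beta$. Its cycles are traced by the \textbf{cyclic walk}. Repeat the rings of $[0,\beta)$ periodically and let $W(t)$ be the position at time $t$ of the particle started at the origin, so that $W(k\beta)=\pi^k(0)$. Let $\cI$ be the set of points on infinite cycles, and put $m:=\P(0\in\cI)$.

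T\'oth \cite{Toth} conjectured that $m>0$ when $d\ge3$ and $\beta$ is large. Behind the conjecture is the picture that the cyclic walk behaves like a random walk, although it uses the same rings again in every period. Elboim and Sly \cite{ES} established this picture for $d\ge5$. Their induction rests on the walk avoiding its past, which a random walk fails to do in dimensions three and four. We prove the Brownian limit in all the dimensions of the conjecture.

\begin{mainthm}\label{t:main}
Let $d\ge3$ and let $\beta$ be sufficiently large. Then $m>0$, and there is $\sigma=\sigma(d,\beta)\in(0,\infty)$ such that, conditionally on $0\in\cI$,
\[
\big(W(Nt)/\sqrt N\big)_{t\ge0}\longrightarrow\big(\sigma B(t)\big)_{t\ge0},\qquad N\to\infty,
\]
in law for the topology of locally uniform convergence. Here $B$ is a standard Brownian motion in $\R^d$.
\end{mainthm}

The positivity of $m$ is obtained in the first step of the proof. The main content of the theorem is the scaling limit. We also get the following, where $\La_r$ is the cube of radius $r$ around the origin.

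\begin{mainthm}\label{t:second}
Under the same assumptions, there are almost surely infinitely many infinite cycles. For every $\eps>0$ and all large $r$, the probability that the cycle of the origin is finite and leaves $\La_r$ is at most $r^{-1+\eps}$.
\end{mainthm}

In three dimensions the exponent $1$ is that of the probability that a random walk returns from distance $r$.

The proof starts from an exact identity: after the finite cycles are exposed, the other cycles have the hitting probabilities of a doubly stochastic Markov chain. This chain could be trapped by the finite cycles, and it could be made superdiffusive by their drift. We rule out traps by a Peierls argument, and we bound the drift by showing that large finite cycles enclose little area. Finally, exchanging the futures of two cycles shows that the increments of the limit are independent.

\subsection{Previous works}

\subsubsection{Long cycles}
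Long cycles were found on the complete graph by Schramm \cite{Schramm} and on trees by Angel \cite{Angel} and Hammond \cite{Hammond}. See \cite{Klippel,KLM} for recent work on sparse random graphs and trees. On $\Z^d$ the closest result is \cite{ES}. It gives a quantitative coupling with Brownian motion for $d\ge5$, whereas our theorem has no rate. We do not use its results.

\subsubsection{Tools}
The determinant computation in Lemma~\ref{l:chain} reflects the known fact that the interchange process acts on exterior powers as a free system, which underlies the formulas of Alon and Kozma \cite{AK}. It is also a relative of Wilson's algorithm \cite{Wilson}. The trees in Section~\ref{s:trees} are modelled on R\'ath's \cite{Rath}. Homogenization with a divergence-free drift goes back to Oelschl\"ager \cite{Oel}, and Kozma and T\'oth \cite{KT} treated elliptic walks with a square integrable stream tensor. Our chain is degenerate, and the bound on its stream tensor has to be proved. The area estimate follows the construction of Young's integral \cite{Young}, and the surgery in Section~\ref{s:limit} is in the spirit of Lyons and Schramm \cite{LS}.

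\subsection{Extensions and open problems}
The size of $\beta$ is used only in Proposition~\ref{p:good}. We expect Theorem~\ref{t:main} to hold whenever $m>0$, but we do not prove this. We also expect that $\sigma^2\to2$ as $\beta\to\infty$, and that the finite cycles converge to a Brownian loop soup.

\subsection{Related models}
Weighting $\pi$ by $2$ to the number of cycles gives the quantum Heisenberg ferromagnet \cite{Toth}. Spontaneous magnetization for that model in $d\ge3$ was recently proved in \cite{OAI}. That theorem concerns a different measure and does not address the shape of the cycles. Another deterministic walk in a random environment is the Lorentz mirror model, for which Elboim, Gloria and Hern\'andez \cite{EGH} proved diffusivity in $d\ge4$ up to times that grow as the density of mirrors decreases.

\subsection{Organization of the paper}
Section~\ref{s:chain} introduces the Markov chain. Section~\ref{s:trees} shows that regions without infinite cycles are rare, and Section~\ref{s:switch} turns this into a local Poincar\'e inequality. Section~\ref{s:escape} bounds the probability of closing a large cycle and proves Theorem~\ref{t:second}. The drift is bounded in Section~\ref{s:drift} and the chain is homogenized in Section~\ref{s:hom}. Theorem~\ref{t:main} is proved in Section~\ref{s:limit}.

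\section{Networks and the exposed chain}\label{s:chain}

\subsection{Constant policy}
We write $|x|$ for the sup norm, $\La_r(x):=x+\La_r$, and $\|\cdot\|_p$ for the norm of $L^p(\P)$. In Section~\ref{s:trees} the constants $C,c$ depend only on $d$. From Section~\ref{s:switch} on they may also depend on $\beta$ and on the other fixed parameters.

\subsection{Gates and wires}
Let $Q$ be a cube and $I\subset[0,\beta)$ an interval. For a permutation $s$ of $Q$, let $E_s$ be the event that during $I$ no edge leaving $Q$ rings and the rings inside $Q$ compose to $s$. This event has positive probability. Let $\mu$ be a law on the permutations of $Q$, and let $p>0$ satisfy $p\mu(s)\le\P(E_s)$ for all $s$. On $E_s$, declare the \textbf{site} $Q\times I$ to be a \textbf{gate} with probability $p\mu(s)/\P(E_s)$, using an independent coin. The site is then a gate with probability $p$, and in that case its permutation has law $\mu$.

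We use families of sites such that no edge touches two of them at the same time. The \textbf{frozen data} consist of the set of gates and of all rings outside them. Given the frozen data, the permutations of the gates are independent. The law $\mu$ will be either uniform or of the form $(1-\kappa)\delta_{\rm id}+\kappa\delta_{(x\,y)}$. In the second case we regard the gate as involving only $x$ and $y$.

Take time modulo $\beta$. The gates and the points $(x,0)$ are called \textbf{junctions}. They divide the trajectories into \textbf{wires}, and each junction matches its input wires with its output wires. We write $x$ for the wire arriving at $(x,0)$ and $x^+$ for the wire leaving it. We modify this network in two ways.
\begin{enumerate}
\item \textbf{Cutting} a wire turns its first half into a \textbf{sink} and its second half into a \textbf{source}. Cutting at the point $x$ makes $x$ a sink and $x^+$ a source.
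\item A \textbf{soft pin} at $x$, with parameter $h$, adds an auxiliary source and an auxiliary sink. With probability $h$, independently, $x$ is \textbf{pinned}: $x$ is matched to the auxiliary sink and the auxiliary source to $x^+$. Otherwise $x$ is matched to $x^+$ and the auxiliary source to the auxiliary sink.
\end{enumerate}
We always cut at all points outside some finite set. The determinants and sums in this section therefore involve finitely many wires. A \textbf{closed cycle} is a periodic sequence of matched wires.

\subsection{Exposure}
An \textbf{exposure} reveals the frozen data and all closed cycles. It may then follow trajectories from sources, one junction at a time, making its choices according to what it has seen. Revealed wires are deleted, and the next wire of a partly revealed trajectory becomes a source.

Given an exposure, the matchings of the remaining wires are independent across junctions, conditioned on forming no closed cycle. Before this conditioning, each matching is deterministic, uniform, or a biased choice between the two matchings of two wires. Let $\sP(e,f)$ be the probability, before the conditioning, that $e$ is matched to $f$. We call the Markov chain with this kernel \textbf{the chain}. The rows of $\sP$ sum to one except at sinks, and its columns sum to one except at sources.

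Let $\tau e$ be the sink at which the true trajectory from $e$ ends. For a bounded function $a$ on the sinks, its \textbf{harmonic extension} $v(e)$ is the mean of $a$ at the end of the chain started from $e$.

\begin{lem}\label{l:chain}
Given an exposure, the chain ends at a sink almost surely, and the following hold.
\begin{enumerate}
\item $\E[a(\tau e)]=v(e)$ for every remaining wire $e$.
\item If there are no uniform gates, then for distinct sources $s,s'$,
\[
\operatorname{Re}\E\big[a(\tau s)\overline{a(\tau s')}\big]\le\operatorname{Re}\big(v(s)\overline{v(s')}\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Pi$ be the $0$--$1$ matrix of the unconditioned matchings, so that $\E\Pi=\sP$. For a sink $t$, let $E_{te}$ be the matrix unit in row $t$ and column $e$. Then
\[
\det(I-\Pi-zE_{te})=\mathbf 1\{\text{no closed cycle}\}\,\big(1-z\mathbf 1\{\tau e=t\}\big).
\]
Indeed, a closed cycle gives a left null vector, and otherwise $\Pi$ is nilpotent.

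For each junction, the mean of every minor of its block equals the same minor of the mean block. For two wires this is the identity $1-2\kappa=(1-\kappa)^2-\kappa^2$. For a uniform matching both sides vanish in orders two and higher. By independence, the mean of the left side above is $\det(I-\sP-zE_{te})$. Taking $z=0$ shows that $I-\sP$ is invertible. With $G:=(I-\sP)^{-1}$, the coefficient of $z$ shows that $\tau e=t$ has conditional probability $G(e,t)$. This proves (1).

For (2), expose the trajectory of $s$ one junction at a time. By (1), the value of the current harmonic extension at the tip and its value at $s'$ are martingales. Suppose the tip $e_1$ enters a junction whose other input $e_2$ is remaining. Let $\sP',v'$ be obtained by fixing the matching there. Then $v'-v=G(\sP'-\sP)v'$, and $(\sP'-\sP)v'=\zeta(\mathbf 1_{e_1}-\mathbf 1_{e_2})$ for some $\zeta$. The two increments are therefore $\zeta(1-G(e_1,e_2))$ and $-\zeta G(s',e_2)$. The column sums show that chains started from all the sources make in total one expected visit to each wire. Hence $G(e_1,e_2)\le1$, and the increments have nonpositive covariance.
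\end{proof}

If $v$ is a real, finitely supported harmonic extension and $\Theta(0)=0$, the row and column sums give
\begin{equation}\label{e:energy}
\sum_{e,f}\sP(e,f)\big[\Theta(v(f))-\Theta(v(e))-\Theta'(v(e))(v(f)-v(e))\big]=\sum_{\rm sinks}\Theta(v)-\sum_{\rm sources}\Theta(v).
\end{equation}
For $\Theta(t)=t^2$ the bracket equals $(v(f)-v(e))^2$.

\section{Infinite cycles are everywhere}\label{s:trees}

The boxes of level $0$ are the translates of $[0,L)^d$ by $L\Z^d$. A box of level $j+1$ is a cubical array of $b^d$ boxes of level $j$, its \textbf{sub-boxes}. Here $b=b(d)$ is a large odd number, and the box containing the origin is always the central sub-box. Distances between boxes of one level are measured in units of their side. Boxes are \textbf{adjacent} if they share a face.

Given labels good and bad at level $0$, call a higher box \textbf{bad} if it has two bad sub-boxes at distance at least $20$, and \textbf{good} otherwise. The bad sub-boxes of a good box lie in a cube of side $20$. We fix such a cube and call the sub-boxes outside it the \textbf{bulk}. The goal of this section is the following.

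\begin{prop}\label{p:good}
For all large $\beta$ there are $L$ and a random labelling such that each box of level $j$ is bad with probability at most $2e^{-2^j}$, and each good box of level at least $1$ meets $\cI$. In particular $m>0$.
\end{prop}

\subsection{Mixers}
Let $\ell$ be a large integer and $n:=\ell^d$. Use the sites $(v+[0,\ell)^d)\times[i,i+1)$ with $v\in2\ell\Z^d$ and $0\le i<J$, and take $\mu$ uniform. Choose an admissible $p=p(\ell)\le1/40$ and put $J:=\lfloor1/(20p)\rfloor$. We call these gates \textbf{mixers}. Let $L$ be the first multiple of $2\ell$ above $\sqrt\beta$. We fix $\ell$ first and then take $\beta$ large.

An output of a mixer is \textbf{free} if it runs until time $J$ without entering a mixer and without moving farther than $\sqrt L$. Free inputs are defined in the same way, going back to time $0$. A mixer is \textbf{proper} if at least half of its inputs and half of its outputs are free. A given input or output fails to be free with probability at most $pJ+o(1)\le1/20+o(1)$. So the mean number $\nu$ of proper mixers in a box of level $0$ is at least $cL^d/n$.

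A \textbf{line} from one proper mixer to another is a trajectory that leaves the first on a free output, crosses the interval $[J,\beta]$, and enters the second on a free input. A box $Q$ of level $0$ is \textbf{regular} if the following two conditions hold.
\begin{enumerate}
\item $Q$ and each adjacent box contain between $\nu/2$ and $2\nu$ proper mixers.
\item For all sets $A,A'$ of proper mixers in these boxes with $|A|\ge\nu/\sqrt n$ and $|A'|\ge\nu/8$, at least $c_0n|A|$ lines go from $A$ to $A'$ within distance $3L$ of the centre of $Q$.
\end{enumerate}
Regularity depends only on the frozen data within distance $4L$ of the centre.

\begin{claim}\label{c:regular}
There is $c_0=c_0(d)\in(0,1)$ such that, for large $n$, a box is regular with probability tending to one as $\beta\to\infty$.
\end{claim}

\begin{proof}
Condition (1) follows from Chebyshev's inequality, since being proper depends only on a neighbourhood of radius $O(\sqrt L)$. Condition on the time interval $[0,J]$. The free outputs of $A$ give a set $S$ of at least $n|A|/2$ particles at time $J$. The free inputs of $A'$ give a set $S'$ of at least $cL^d$ points at time $\beta$. Kill particles at distance $3L$ from the centre, and let $X$ count the particles of $S$ that arrive in $S'$. The heat kernel lower bound for simple random walk in a cube gives $\E X\ge cn|A|$.

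Let $u$ solve the backward heat equation with terminal value $\exp(-\mathbf 1_{S'})$, and with value $1$ for killed particles. The product of $u$ over the particles of $S$ is a supermartingale. Indeed, an edge $xy$ with two live particles contributes $0$ to its drift, in place of a positive multiple of $(u(x)-u(y))^2$; this is Liggett's comparison \cite{Liggett}. Thus $\E e^{-X}\le e^{-\E X/2}$, and $\P(X\le\E X/4)\le e^{-c\sqrt n\nu}$. There are at most $2^{C\nu}$ pairs $A,A'$, so a union bound finishes the proof.
\end{proof}

Fix $R\le\infty$. A wire is \textbf{blocked} if it lies on a finite cycle of $\pi$ contained in $\La_R$. A proper mixer is \textbf{light} if at most $c_0n/2$ of its inputs are blocked. A box of level $0$ is \textbf{good} if it is regular and contains at least $\nu/4$ light mixers.

The labelling in Proposition~\ref{p:good} is the one with $R=\infty$. A light mixer then has a free input on an infinite cycle, so good boxes of level at least $1$ meet $\cI$. A box which is bad for $R=\infty$ is bad for all large $R$. It therefore suffices to prove the probability bound for finite $R$.

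\subsection{Trees of interfaces}
An \textbf{interface} is a pair $(Q,Q')$ of adjacent boxes with $Q$ bad and $Q'$ good. A \textbf{tree of height $j$} is a binary tree of interfaces, with root at level $j$ and $2^j$ leaves at level $0$, with the following property. The two successors of $(Q,Q')$ lie in $Q\cup Q'$, their bad boxes are at distance at least $20$, and their good boxes are connected to the bulk of $Q'$ through good sub-boxes of $Q\cup Q'$.

The tree is \textbf{accessible} in a good box $Q^\circ$ of level $j+1$ if its root lies in $Q^\circ$, the good box of the root is connected to the bulk through good sub-boxes of $Q^\circ$, and all sub-boxes of all strict ancestors of $Q^\circ$ are good. A given $Q^\circ$ contains at most $C^{2^j}$ possible trees.

For an interface $(Q,Q')$ of level $0$, call a mixer \textbf{attached} if it is a light mixer of $Q'$, or if it is a proper mixer of $Q$ sending at least $c_0n/4$ unblocked lines to light mixers of $Q'$. Put $k:=\lceil c_0^2\nu/32\rceil$. A \textbf{test set} for the interface consists of the $i$-th inputs of $k$ attached mixers, for a single index $i$, all of these inputs being blocked.

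\begin{claim}\label{c:tree}
Almost surely, if a box of level $i$ is bad, then for some $j\ge i$ there is a tree of height $j$ which is accessible in its ancestor of level $j+1$. Every interface of level $0$ whose bad box is regular has a test set.
\end{claim}

\begin{claim}\label{c:test}
Let $T$ be a union of test sets of $\lceil2^{j-1}\rceil$ leaves of an accessible tree of height $j$. Cut the wires of $T$ and the points outside $\La_R$. Consider an exposure which reveals only blocked wires, and let $g$ be the probability that the chain ends in $T$. Then the sum of $g$ over the remaining sources of $T$ is at most $Cn^{-1/4}|T|$.
\end{claim}

We first deduce the proposition from these claims.

\begin{proof}[Proof of Proposition~\ref{p:good}]
Fix $Q^\circ$ of level $j+1$. We show that it contains an accessible tree with probability at most $e^{-2^j}$; summing over $j$ then gives the proposition. Different leaves are far enough apart for their regularity to be independent. By Claim~\ref{c:regular}, trees in which at least half of the leaves have an irregular bad box contribute at most $\frac12e^{-2^j}$.

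Any other tree provides a set $T$ as in Claim~\ref{c:test}. Given the frozen data, there are at most $C^{2^j}(n2^{4\nu})^{\lceil2^{j-1}\rceil}$ possibilities for $T$. Fix one, make the cuts, and expose the closed cycles. Then repeat the following step $\lceil|T|/2\rceil$ times. Choose the remaining source of $T$ with the smallest current value of $g$, and expose its trajectory. Declare failure if that value exceeds $\eta:=2Cn^{-1/4}$, or if the trajectory does not end in $T$. By Lemma~\ref{l:chain}, the probability of no failure is at most $\eta^{|T|/2}$.

If $T$ does arise from an accessible tree, then every trajectory from $T$ is blocked and ends in $T$. By Claim~\ref{c:test} there is then no failure. Choose $n$ so that $\eta^{c_0^2/64}\le2^{-5}$. The total contribution is at most $C^{2^j}(n2^{-\nu})^{\lceil2^{j-1}\rceil}$. This is at most $\frac12e^{-2^j}$ for large $\beta$, since $\nu\to\infty$.
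\end{proof}

\begin{proof}[Proof of Claim~\ref{c:tree}]
A bad box of level $j$ contains $2^j$ well separated bad boxes of level $0$, taken from one of $C^{2^j}$ families. Only finitely many regular boxes are bad, because $R<\infty$. By Claim~\ref{c:regular} and Borel--Cantelli, there is a largest $j$ such that the ancestor $Q^\circ$ of level $j+1$ has a bad sub-box. Then $j\ge i$ and $Q^\circ$ is good. A path from the bulk of $Q^\circ$ to a bad sub-box gives the root.

Given an interface $(Q,Q')$ of positive level, let $\mathcal C$ be the component of the bulk of $Q'$ among the good sub-boxes of $Q\cup Q'$. Suppose that the bad sub-boxes adjacent to $\mathcal C$ lie in a cube of side $20$. The complement of this cube in $Q\cup Q'$ is connected and meets $\mathcal C$, so it is contained in $\mathcal C$. Then $Q$ is good, a contradiction. Hence two of these bad sub-boxes are at distance at least $20$, and they give the successors.

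Now let $(Q,Q')$ have level $0$, with $Q$ regular. Take a set $A$ of $\lceil\nu/4\rceil$ proper mixers of $Q$ which are not light. At least $c_0n|A|$ lines go from $A$ to the light mixers of $Q'$. If half of them are blocked, the light mixers have at least $c_0n\nu/8$ blocked inputs. Otherwise at least $c_0|A|/4$ mixers of $A$ are attached, and each has at least $c_0n/2$ blocked inputs. In both cases the attached mixers have at least $c_0^2n\nu/32$ blocked inputs, and some index $i$ occurs at least $k$ times.
\end{proof}

\begin{proof}[Proof of Claim~\ref{c:test}]
For a mixer $a$, let $g(a)$ be the mean of $g$ over its remaining outputs, or $0$ if there are none. This is the value of $g$ on each remaining input. By \eqref{e:energy},
\[
\cD:=\sum_a\sum_{o\text{ remaining output of }a}(g(o)-g(a))^2\le|T|\le C\nu2^j .
\]
An unblocked line from $a$ to $a'$ starts with an output $o$ such that $g(o)\le g(a')$, since it either reaches $a'$ or is cut outside $\La_R$. So if $g(a)>g(a')$, it contributes at least $(g(a)-g(a'))^2$ to $\cD$.

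For a good box of level $0$, let $\hat g$ be a median of $g$ over its light mixers. For a higher good box, let $\hat g$ be the mean of $\hat g$ over its bulk. Let $\cD_i$ be the sum of $(\hat g(Q)-\hat g(Q'))^2$ over adjacent good boxes of level $i$.

At level $0$, apply regularity to the upper half of the light mixers in the box with the larger median and to the lower half in the other. At most half of the guaranteed lines are blocked, so $\cD_0\le C\cD/(n\nu)\le C2^j/n$.

At higher levels, the bulks of two adjacent good boxes form an array with two cubes of side $20$ removed. As $d\ge3$, nearby points of this set are joined in it by paths of bounded length. A function on it therefore extends to the array with its Dirichlet energy multiplied by a constant independent of $b$. The Poincar\'e inequality in the array gives $\cD_{i+1}\le Cb^{2-d}\cD_i$. We choose $b$ so that $\cD_{i+1}\le\cD_i/8$.

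Compare $\hat g$ at the good box of a tree vertex of level $i$ with $\hat g$ at the good box of its predecessor. The difference is at most $C$ times the square root of the part of $\cD_i$ inside the predecessor. The $2^{j-i-1}$ predecessors are disjoint, so the average difference is at most $C(2^{i-j}\cD_i)^{1/2}\le C2^{-i}n^{-1/2}$.

Above the root, accessibility lets us continue through the ancestors of $Q^\circ$, at total cost $C\sum_{i\ge j}\cD_i^{1/2}\le Cn^{-1/2}$. Along these ancestors $\hat g\to0$, because $g$ has finite support. Thus the average of $\hat g(Q')$ over the leaves $(Q,Q')$ is at most $Cn^{-1/2}$.

Fix a leaf, let $\cD'$ be the part of $\cD$ in it, and put $\Delta:=n^{-1/4}$. Let $A$ be the set of light mixers of $Q'$ with $g>\hat g(Q')+\Delta$. If $|A|\ge\nu/\sqrt n$, regularity gives $\cD'\ge cn|A|\Delta^2$. So in any case $|A|\le Cn^{-1/2}(\nu+\cD')$.

Next consider the attached mixers of $Q$ with $g>\hat g(Q')+2\Delta$. Each sends $c_0n/4$ unblocked lines to light mixers of $Q'$. At most $n|A|$ of all these lines end in $A$, and each of the others contributes $\Delta^2$ to $\cD'$. So there are at most $Cn^{-1/2}(\nu+\cD')$ such mixers. Summing over the leaves, and using $g\le1$ and $|T|\ge c\nu2^j$, proves the claim.
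\end{proof}

\section{Switches and a local Poincar\'e inequality}\label{s:switch}

We now fix $\beta$ and use a different family of gates. It lets two nearby cycles communicate whatever lies between them.

Let $j_0$ be large, put $D:=b^{j_0}L$, and call the boxes of level $j_0$ \textbf{cells}. For each ordered pair with $0<|x-y|\le2D$, use the cube $\La_{2D}(x)$ and the law $(1-\kappa)\delta_{\rm id}+\kappa\delta_{(x\,y)}$. Sort the pairs into finitely many classes according to $y-x$ and to $x+\zeta$ modulo $10D$. Here $\zeta$ is an independent uniform vector modulo $10D$, which makes the construction stationary and ergodic. Each class receives its own time interval; the intervals are consecutive and end at $\beta$.

By taking the intervals short, and then $\kappa$ small, we can take $p$ as close to one as we wish. These gates are called \textbf{switches}, and from now on they are the only gates. The switch of the pair $(x,y)$ is located at $x$.

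Let $x^*$ be the point of $\cI$ nearest to $x$, with ties broken in a translation invariant way. Two wires are \textbf{joined} in a region if they are the ends of a sequence of wires in which consecutive ones share a junction in that region.

\begin{lem}\label{l:radius}
There is a stationary field $\cR(x)\ge1$, with all moments finite, such that the following hold.
\begin{enumerate}
\item Any path that moves forward in time for one period along rings and switches, and passes within $2D$ of $x$, has at most $\cR(x)$ steps and stays in $\La_{\cR(x)}(x)$.
\item For each neighbour $y$ of $x$, the wires $x^*$ and $y^*$ are joined in $\La_{\cR(x)}(x)$ by wires of infinite cycles.
\item If the cycle of $x$ leaves $\La_{\cR(x)}(x)$, then $x$ is joined to $x^*$ there, using infinite cycles and an initial piece of the forward trajectory of $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cR(x)$ be the least radius with these properties. We show that they hold at radius $r$ with probability at least $1-Ce^{-r^c}$. For (1), a path uses boundedly many switches, and the expected number of paths with $i$ rings is at most $C^{i+1}/i!$.

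Call a cell \textbf{calm} if three conditions hold: every trajectory visiting it has diameter less than $D$ during that period; no edge within distance $D$ of it rings during the switch intervals; and every pair with an endpoint in it has its switch. Given $\zeta$, cells at distance at least $20$ are calm independently. Their probability of being calm can be made arbitrarily close to one.

Call the other cells \textbf{restless}, and extend this label to higher levels by the rule used for bad boxes. Counting binary trees shows that a box of level $j$ is restless with probability at most $\exp(-2^{j-j_0})$. A cell is \textbf{fine} if it is good and calm. Points of two touching fine cells have a common switch, and they do not move during the switch intervals.

Consider a path of touching cells, none of them fine, of diameter at least $5b^jL$, where $j\ge j_0$. We claim that it meets a bad or restless box of level $j$. This is clear for $j=j_0$. Suppose it holds for $j$ but fails for some path at level $j+1$. Take a subpath of diameter between $5b^{j+1}L$ and $6b^{j+1}L$. The bad or restless sub-boxes that it can meet lie in $2\cdot8^d$ cubes of side $20b^jL$. For large $b$, the subpath crosses a slab of width $8b^jL$ missing all these cubes. This contradicts the claim for $j$.

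By Proposition~\ref{p:good}, with probability at least $1-Ce^{-r^c}$ the cube $\La_{r/20}(x)$ contains a fine cell, and all clusters of non-fine cells near $\La_{r/10}(x)$ have diameter at most $r/10$. Let $\mathcal K$ be the union of the cells meeting $\La_{r/10}(x)$ and the clusters touching them. Let $\mathcal V$ be the infinite component of its complement, and let $\Sigma$ consist of the cells of $\mathcal V$ touching $\mathcal K$. These cells are fine. They form a connected set, since the exterior boundary of a finite $*$-connected set is connected \cite{Timar}. Each contains a point of $\cI$, so all points of $\cI\cap\Sigma$ are joined.

Finally, an orbit that starts in $\mathcal K$ and reaches $\mathcal V$ first does so in $\Sigma$. Indeed, during that period its trajectory passes from $\mathcal K$ to a cell of $\Sigma$, and so has diameter less than $D$. This proves (2) and (3).
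\end{proof}

Suppose that only wires of finite cycles are exposed, and let $U\supset\cI$ be the set of remaining points. Let $F$ be a function on the remaining wires. A \textbf{jump} of $F$ is its difference between a remaining input and a remaining output of one junction. We ignore auxiliary wires, but we count $F(x)-F(x^+)$ even when $x$ is cut.

Let $\cE(F)$ be the sum of the squared jumps, and let $S(x)$ be the sum of the absolute jumps in $\La_{\cR(x)}(x)$. Define
\[
\bar F(x):=F(x^*),\qquad Y(x):=|\nabla\bar F(x)|+|F(x)-\bar F(x)|\mathbf 1_U(x),
\]
where $\nabla$ is the lattice gradient. Lemma~\ref{l:radius} gives
\begin{equation}\label{e:poin}
|\nabla\bar F(x)|\le CS(x),\qquad Y(x)\le CS(x)\ \text{ if the cycle of $x$ leaves }\La_{\cR(x)}(x).
\end{equation}
For the second bound we need the initial piece in (3) to be unexposed. This is automatic for $x\in U$ if no wire near $x$ starts an exposed segment.

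Apart from those at cuts, the squared jumps of a harmonic extension are bounded by a constant times the left side of \eqref{e:energy} with $\Theta(t)=t^2$. We always take $h\le1/2$.

\begin{cor}\label{c:Y}
Cut either the points outside $\La_r$, or the points of $\La_r$ and those outside $\La_{2r}$. Put soft pins with parameter $h\ge0$ on the other points and expose the closed cycles. Let $F$ be the harmonic extension of a function bounded by one and constant on each cut region. Then
\[
\sum_y\|Y(y)\|_{3/2}\le C\big(r^{d/2}(\E\,\cE(F))^{1/2}+r^{d-1}+h^{2/3}r^d\big).
\]
\end{cor}

\begin{proof}
Let $\cE_z$ be the part of $\cE(F)$ located at $z$. By H\"older's inequality,
\begin{equation}\label{e:S}
\|S(y)\|_{3/2}\le C\sum_z\P\big(\cR(0)\ge|z-y|\big)^{1/6}(\E\,\cE_z)^{1/2}.
\end{equation}
Outside $\La_{3r}$, the term $\cE_z$ vanishes unless $\cR(z)\ge|z|-2r$. So Cauchy--Schwarz bounds the sum over $y$ by the first two terms.

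It remains to consider $y\in U$ whose cycle stays in $\La_{\cR(y)}(y)$. If this cube lies in one cut region, then $F(y)=\bar F(y)$. Otherwise it meets the boundary of a cut region or contains a pinned point. These two cases give the last two terms.
\end{proof}

\section{Escaping from a few points}\label{s:escape}

Fix $\eps\in(0,1)$ and put $\delta:=\eps/(5d)$. Let $\mathcal T_r$ be the event that $\cR(x)\le(r+|x|)^\delta$ for all $x$. The probability of its complement decays faster than any power of $r$.

\begin{lem}\label{l:escape}
Let $r$ be large and $R\ge3r$. Cut at one, two or three points of $\La_r$, and outside $\La_R$. Consider an exposure which reveals only closed cycles and segments of finite cycles starting at the inner cut points. Let $g$ be the probability that the chain ends at an inner cut point. On $\mathcal T_r$, every remaining $q\notin\La_{2r}$ satisfies $g(q)\le r^{-1+\eps}$.
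\end{lem}

\begin{proof}
Let $\lambda:=g(q)>0$ and $F:=\min(g,\lambda)$. Apply \eqref{e:energy} with $\Theta'(t)=2\min(t,\lambda)$. The bracket is at least $(F(f)-F(e))^2$, and the sum over sinks is at most $6\lambda$. The sum over sources controls the jumps at the outer cuts. Hence $\cE(F)\le C\lambda$, and on $\mathcal T_r$,
\begin{equation}\label{e:weighted}
\sum_x(r+|x|)^{-2d\delta}S(x)^2\le C\lambda .
\end{equation}

By the maximum principle, there is a path of the chain from $q$ to an inner cut point along which $g\ge\lambda$. By Lemma~\ref{l:radius}(1), it contains points $y_1,\dots,y_k$ with $cr^{1-\delta}\le k\le r$, $\frac54r\le|y_i|\le\frac74r$ and $|y_i-y_j|\ge|i-j|$. They are not on closed cycles and are far from the cuts. So \eqref{e:poin} gives $\lambda\le\bar F(y_i)+CS(y_i)$.

The function $\bar F$ has finite support. Writing it in terms of the gradient of the Green function of $\Z^d$, we get
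\[
k\lambda\le C\sum_x\theta(x)S(x),\qquad\theta(x):=\sum_i(1+|x-y_i|)^{1-d}.
\]
Since $d\ge3$,
\[
\sum_x(r+|x|)^{2d\delta}\theta(x)^2\le Cr^{2d\delta}\sum_{i,j}(1+|i-j|)^{2-d}\le Cr^{2d\delta}k\log r .
\]
Cauchy--Schwarz and \eqref{e:weighted} now give $\lambda\le Cr^{2d\delta}(\log r)/k\le r^{-1+\eps}$.
\end{proof}

Let $M_r$ be the number of $x\in\La_r$ such that $\pi x,\pi^2x,\dots$ leaves $\La_{2r}$ before visiting $\La_r$. Let $M_r^{\rm f}$ count those which lie on finite cycles. Each such $x$ uses a ring on an edge leaving $\La_r$, so $\|M_r\|_p\le C_pr^{d-1}$ for all $p$.

\begin{cor}\label{c:cross}
We have $\|M^{\rm f}_r\|_3\le C+Cr^{-1+\eps}\|M_r\|_3$.
\end{cor}

\begin{proof}
Cut at three distinct points of $\La_r$ and outside $\La_R$. Expose the closed cycles. Then expose the three trajectories until they visit $\La_r$ or leave $\La_{2r}$. If all three leave, expose their continuations one at a time, stopping if the current value of $g$ at the tip exceeds $r^{-1+\eps}$. By Lemma~\ref{l:chain}, the conditional probability that we never stop and that all three end at inner cut points is at most $r^{-3+3\eps}$.

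By Lemma~\ref{l:escape}, this happens whenever $\mathcal T_r$ holds and the three points lie on finite cycles inside $\La_R$. Letting $R\to\infty$ and summing over the three points,
\[
\E\big[M^{\rm f}_r(M^{\rm f}_r-1)(M^{\rm f}_r-2)\big]\le r^{-3+3\eps}\E M_r^3+Cr^{3d}\,\P(\mathcal T_r^c).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:second}]
The tail bound is the preceding argument with a single cut at the origin, stopping the first exposure only when the trajectory leaves $\La_{2r}$. Next cut at the origin and expose only the closed cycles. Lemmas~\ref{l:chain} and~\ref{l:escape}, with $R\to\infty$, bound the probability that the forward orbit of $y$ reaches $0$. By symmetry,
\begin{equation}\label{e:same}
\P(0\text{ and }y\text{ lie on the same cycle})\longrightarrow0,\qquad|y|\to\infty .
\end{equation}
The number of infinite cycles is almost surely constant, and $\cI$ has density $m>0$. If this number were $k<\infty$, a fraction at least $m^2/k-o(1)$ of the pairs in a large cube would share a cycle. This contradicts \eqref{e:same}.
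\end{proof}

\section{The drift of the finite cycles}\label{s:drift}

From now on we expose only whole finite cycles. Let $K(x,y)$ be the probability that the chain started at $x^+$ reaches time $\beta$ at the point $y$. This kernel is doubly stochastic on $U$. For finitely supported $\varphi$ and $F:U\to\R$, put
\[
\cQ(\varphi,F):=\sum_{x\in U}\varphi(x)(KF-F)(x).
\]
We want to bound $\cQ$ by the gradients of its two arguments. Along a lattice path, let $\int\varphi\,d\bar F$ be the sum of $\frac12(\varphi(y)+\varphi(y'))(\bar F(y')-\bar F(y))$ over the steps $y\to y'$.

Follow the trajectory of a finite cycle once around, starting from its lexicographically first point. For $\rho=1,2,4,\dots$, divide it into \textbf{$\rho$-steps}, each ending when it first reaches distance $\rho$ from its start, and one last incomplete piece. Let
\[
\Psi_\rho(y):=\rho^{2-d}\,\#\{\rho\text{-steps of finite cycles that start in }\La_{20\rho}(y)\},\qquad\Psi:=\sum_\rho\Psi_\rho .
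\]
The field $\Psi$ plays the role of the size of a stream tensor. The two results of this section are the following.

\begin{lem}\label{l:flux}
We have
\begin{equation}\label{e:flux}
\cQ(\varphi,F)=\sum_x\ell_x(\varphi,F)-\sum_{\gamma\ \rm exposed}\oint_\gamma\varphi\,d\bar F .
\end{equation}
Here $\ell_x$ is a linear combination of products $(\varphi(y)-\varphi(y'))(F(z)-F(z'))$. The points $y,y'$ lie in $\La_{\cR(x)}(x)$, and each of $z,z'$ lies in that cube or equals $w^*$ for some $w$ in it. The coefficients have total size at most $C\cR(x)$. They are determined, covariantly, by the configuration and by which cycles meeting that cube are exposed.

Moreover, for any collection of finite cycles,
\begin{equation}\label{e:area}
\sum_\gamma\Big|\oint_\gamma\varphi\,d\bar F\Big|\le C\|\nabla\varphi\|_\infty\sum_y|\nabla\bar F(y)|\,\Psi(y),
\end{equation}
where $\Psi$ need only count the cycles in the collection.
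\end{lem}

\begin{prop}\label{p:psi}
We have $\|\Psi_\rho(0)\|_3\le C\rho^{-1/10}$. In particular $\Psi(0)\in L^3$.
\end{prop}

By H\"older's inequality, the lemma implies
\begin{equation}\label{e:Q}
\E|\cQ(\varphi,F)|\le C\Big(1+\sup_y\|\Psi(y)\|_3\Big)\|\nabla\varphi\|_\infty\sum_y\|Y(y)\|_{3/2},
\end{equation}
where $\Psi$ counts only the exposed cycles. We use this to prove the proposition.

\begin{proof}[Proof of Proposition~\ref{p:psi}]
Take $\eps=1/20$. Except with super-polynomially small probability in $\rho$, trajectories near $\La_{20\rho}$ move less than $\rho/100$ in a period. Each $\rho$-step then contains its own crossing, counted by one of boundedly many translates of $M^{\rm f}_{\lfloor\rho/10\rfloor}$. The number of steps is always bounded by the number of rings nearby, times two. So for large $\rho$, Corollary~\ref{c:cross} gives
\begin{equation}\label{e:psi}
\|\Psi_\rho(0)\|_3\le C\rho^{2-d}+C\rho^{1-d+\eps}\|M_{\lfloor\rho/10\rfloor}\|_3 .
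\end{equation}
The trivial bound on $M_r$ yields $\|\Psi_\rho(0)\|_3\le C\rho^\eps$. We now use this to improve the bound on $M_r$.

Cut the points of $\La_r$ and those outside $\La_{2r}$, and expose the closed cycles. Let $g$ be the probability that the chain ends outside $\La_{2r}$, and put $\mu:=\sum_{x\in\La_r}g(x^+)$. Then $\E\mu=\E M_r$ by Lemma~\ref{l:chain}. Applying \eqref{e:energy} to $1-g$ gives $\cE(g)\le C\mu$.

Choose $\varphi=1$ on $\La_r$ and $\varphi=0$ outside $\La_{2r}$, with $\|\nabla\varphi\|_\infty\le C/r$. Then $\cQ(\varphi,g)=\mu$. The exposed cycles lie in $\La_{2r}$, so scales $\rho>100r$ contribute $O(1)$ to their $\Psi$, which therefore has $L^3$ norm at most $Cr^\eps$. By \eqref{e:Q} and Corollary~\ref{c:Y},
\[
\E M_r\le Cr^{-1+\eps}\big(r^{d/2}(\E M_r)^{1/2}+r^{d-1}\big).
\]
Hence $\E M_r\le Cr^{d-2+2\eps}$, and $\|M_r\|_3\le\|M_r\|_1^{1/5}\|M_r\|_6^{4/5}\le Cr^{d-1-0.18}$. Substituting into \eqref{e:psi} completes the proof.
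\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:flux}]
Write $KF(x)-F(x)=(KF(x)-F(\pi x))+(F(\pi x)-F(x))$. For the first part, replace the averaged matchings by the true ones, one switch interval at a time. Each switch with two remaining wires contributes a product of three factors. These are a number in $[-1,1]$, the difference of two averages of $\varphi$ at its inputs, and the difference of two values of $F$ reached from its outputs. This has the form required of $\ell_x$.

Let $\gamma_x$ be the trajectory from $x$ during one period. Since $\pi U=U$, the second part contributes
\[
\sum_{x\in U}\big(\varphi(\pi^{-1}x)-\varphi(x)\big)(F-\bar F)(x)+\sum_{x\in U}\int_{\gamma_x}(\varphi(x)-\varphi)\,d\bar F+\sum_{x\in U}\int_{\gamma_x}\varphi\,d\bar F .
\]
The first two sums again have the required form. Every ring is crossed once in each direction, so $\sum_{x\in\Z^d}\int_{\gamma_x}\varphi\,d\bar F=0$. The last sum is therefore minus the sum over the exposed cycles, which proves \eqref{e:flux}.

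For \eqref{e:area}, index the lattice steps of $\gamma$ by $t$. Let $y_\rho(t)$ be the starting point of the current $\rho$-step or incomplete piece, reset to the initial point at the end. Put $\varphi_\rho(t):=\varphi(y_\rho(t))$, and let $F_\rho(t)$ be the mean of $\bar F$ over $\La_{\rho-1}(y_\rho(t))$. With $\Delta$ denoting the forward difference in $t$, set $I_\rho:=\sum_t\varphi_\rho\,\Delta F_\rho$.

Then $I_\rho=0$ for large $\rho$, and $I_1$ differs from $\oint_\gamma\varphi\,d\bar F$ by terms already allowed in \eqref{e:area}. Summation by parts gives
\[
I_\rho-I_{2\rho}=\sum_t(\varphi_\rho-\varphi_{2\rho})(t)\,\Delta F_\rho(t)-\sum_t(F_\rho-F_{2\rho})(t+1)\,\Delta\varphi_{2\rho}(t).
\]
A term is nonzero only at the end of a $\rho$-step or a $2\rho$-step, or at the final reset, which we charge to the preceding step. By the $L^1$ Poincar\'e inequality in a cube, it is at most $C\rho\|\nabla\varphi\|_\infty\cdot\rho^{1-d}\sum|\nabla\bar F|$. The last sum is over the cube of radius $20\rho$ around the start of that step. Now sum over steps, scales and cycles.
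\end{proof}

\section{Homogenization}\label{s:hom}

Let $r\to\infty$ and $hr^2\to\lambda>0$, and let $f$ be continuous on $[-1,1]^d$. Cut outside $\La_r$, put soft pins on $\La_r$, and expose the closed cycles. Let $V_f$ be the harmonic extension of the function equal to $f(x/r)$ at the auxiliary sink of $x$, and to zero at the other sinks. The main result of this section is the following.

\begin{prop}\label{p:hom}
There is a matrix $A$ with positive definite symmetric part such that
\[
r^{-d}\sum_{x\in\La_r}\E\big[|V_f(x)-w_f(x/r)|;\,x\in U\big]\longrightarrow0,
\]
where $w_f\in H^1_0((-1,1)^d)$ solves $\lambda m(w-f)=\operatorname{div}(A\nabla w)$.
\end{prop}

Let $K_0$ be the kernel $K$ when all finite cycles are exposed. For that exposure, define a vector $j_x^\rho(F)$ as follows. Its $i$-th coordinate is obtained by taking $\varphi(y)=y_i$ in \eqref{e:flux}, and keeping only $\ell_x$ and the cycle with first point $x$, the latter only if its trajectory has diameter at most $\rho$.

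A \textbf{corrector} is a random function $\Phi:\cI\to\R$, defined up to a constant, such that $\nabla\bar\Phi$ is a stationary field in $L^{3/2}$, $K_0\Phi=\Phi$, and
\[
\cD(\Phi):=\E\Big[\sum_yK_0(0,y)(\Phi(y)-\Phi(0))^2;\,0\in\cI\Big]<\infty .
\]
Its \textbf{slope} is $\E\nabla\bar\Phi(0)$. Its \textbf{flux} is $J(\Phi):=\lim_{\rho\to\infty}\E j_0^\rho(\Phi)$. This limit exists by \eqref{e:area}, stationarity and Proposition~\ref{p:psi}.

Let $\mathcal A_x$ be the event that some finite cycle meeting $\La_{\cR(x)}(x)$ is not exposed. In the setting of the proposition, $\P(\mathcal A_x)\to0$ uniformly for $x/r$ in compact subsets of $(-1,1)^d$.

\begin{claim}\label{c:lin}
Let $\varphi$ be smooth with compact support. Suppose that $\sum_y\|Y(y)\|_{3/2}\le Cr^{d-1}$, and that $\P(\mathcal A_x)\to0$ uniformly for $x/r$ near the support of $\varphi$. Then
\[
\lim_{\rho\to\infty}\limsup_{r\to\infty}\E\Big|r^{2-d}\cQ(\varphi(\cdot/r),F)-r^{1-d}\sum_x\nabla\varphi(x/r)\cdot j_x^\rho(F)\Big|=0 .
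\]
\end{claim}

\begin{proof}
The part of $\Psi$ coming from cycles of diameter greater than $\rho$ tends to zero in $L^3$, by dominated convergence. So \eqref{e:area} disposes of these cycles. Every other term in \eqref{e:flux} is a bilinear form in local differences, whose range and coefficients have all moments. Linearizing $\varphi$ makes a relative error $O(1/r)$. Exposing all finite cycles changes the term only on an event of vanishing probability. H\"older's inequality concludes the proof.
\end{proof}

\begin{claim}\label{c:corr}
A corrector with slope $p$ satisfies $\cD(\Phi)=-2p\cdot J(\Phi)$. If $\cD(\Phi)=0$, then $\Phi$ is constant. In particular, a corrector is determined by its slope.
\end{claim}

\begin{proof}
Normalize $\bar\Phi(0)=0$. The mean ergodic theorem gives $\E|\bar\Phi(x)-p\cdot x|=o(|x|)$. Take smooth compactly supported functions $\varphi,\chi,\Theta$ with the following properties: $\int\varphi=1$; $\chi=1$ near the support of $\varphi$; and $\Theta(t)=t^2$ near the range of $p\cdot y$ on that support. Expose all finite cycles and put $F(x):=\chi(x/r)\Theta(\Phi(x)/r)$. This function satisfies the hypotheses of Claim~\ref{c:lin}.

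Let $x/r$ be in the support of $\varphi$. Since $K_0\Phi=\Phi$, with probability tending to one we have $r^2(K_0F-F)(x)=\sum_yK_0(x,y)(\Phi(y)-\Phi(x))^2$. By Taylor's formula, the left side is always bounded by a constant times the right side, unless $\cR(x)\ge cr$. Hence $r^{2-d}\E\cQ(\varphi(\cdot/r),F)\to\cD(\Phi)$.

On the other hand, the chain rule and dominated convergence give
\[
r\,\E j_x^\rho(F)=2(p\cdot x/r)\,\E j_0^\rho(\Phi)+o(1).
\]
By Claim~\ref{c:lin}, the same limit equals $\int2(p\cdot y)\,\nabla\varphi(y)\cdot J(\Phi)\,dy=-2p\cdot J(\Phi)$.

If $\cD(\Phi)=0$, then $\Phi$ is constant along each infinite cycle, and it takes the same value on two infinite cycles sharing a switch. It is then constant by Lemma~\ref{l:radius}(2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:hom}]
We may assume that $f$ is real and $|f|\le1$. Write $V=V_f$. On $U\cap\La_r$,
\begin{equation}\label{e:V}
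KV-V=\frac h{1-h}\big(V-f(\cdot/r)\big).
\end{equation}
The value of $V$ at each auxiliary source is within $2h$ of its value at the corresponding sink. So \eqref{e:energy} gives $\cE(V)\le Cr^{d-2}$, and Corollary~\ref{c:Y} gives $\sum_y\|Y(y)\|_{3/2}\le Cr^{d-1}$.

Let $G=G_r$ be any random variables with $|G|\le1$. They will serve to turn convergence of means into convergence in probability. Pass to a subsequence along which $\E G\to\gamma$ and $\E[G\bar V(\lfloor r\,\cdot\rfloor)]\to w$ in $L^1$. This is possible by \eqref{e:poin} and \eqref{e:S}, which also show that $w\in H^1(\R^d)$. As $w$ vanishes outside the cube, $w\in H^1_0((-1,1)^d)$.

Let $\psi$ be smooth with compact support in $(-1,1)^d$. Let $\vartheta_x$ translate all the randomness so that the origin moves to $x$, and define on $\cI$
\[
\Phi_r(y):=r^{1-d}\sum_x\psi(x/r)\,\big(G\,V(x+y)\big)\circ\vartheta_x .
\]
The gradients of $\bar\Phi_r$ are bounded in $L^{3/2}$. Let $\Phi^\psi$ be a weak subsequential limit. We check that it is a corrector.

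Its gradient is stationary, because a unit translation only shifts the argument of $\psi$ by $1/r$. By H\"older's inequality, the terms on which $\mathcal A_x$ occurs can be discarded. For the other terms $K_0(x,\cdot)=K(x,\cdot)$, so \eqref{e:V} gives $K_0\Phi^\psi=\Phi^\psi$. Since $V$ is a martingale along the doubly stochastic chain,
\[
\sum_{x\in U\cap\La_r}\sum_yK(x,y)(V(y)-V(x))^2\le C\cE(V)\le Cr^{d-2}.
\]
Cauchy--Schwarz and weak lower semicontinuity then give $\cD(\Phi^\psi)<\infty$. The slope of $\Phi^\psi$ is $\int\psi\nabla w$.

Now test \eqref{e:V} against $G\varphi(\cdot/r)$, with $\varphi$ smooth and compactly supported in $(-1,1)^d$. On the left we use Claim~\ref{c:lin}, and the fact that $\E j_0^\rho$ is a continuous linear functional of the gradient in $L^{3/2}$. On the right we may replace $U$ by $\cI$ and $V$ by $\bar V$. Since $\bar V$ is nearly constant on cubes of fixed size, the ergodic theorem lets us replace $\mathbf 1_\cI$ by $m$. We obtain
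\begin{equation}\label{e:weak}
\sum_iJ_i(\Phi^{\partial_i\varphi})=\lambda m\int\varphi\,(w-\gamma f).
\end{equation}

Take first $G=1$ and $f=1$. If $w=0$, then every $\Phi^\psi$ is constant by Claim~\ref{c:corr}, which contradicts \eqref{e:weak}. So $w$ is a nonzero function of compact support, and the slopes $\int\psi\nabla w$ span $\R^d$. Hence each $p\in\R^d$ is the slope of a unique corrector $\Phi_p$, which is linear in $p$. Define $A$ by $J(\Phi_p)=-Ap$. Then $p\cdot Ap=\cD(\Phi_p)/2>0$ for $p\ne0$.

For general $G$ and $f$, equation \eqref{e:weak} now says that $w=\gamma w_f$. Choose $G$ to be the sign of $\int\psi\,(\bar V(\lfloor r\,\cdot\rfloor)-w_f)$. This shows that the integral tends to zero in $L^1(\P)$ for every $\psi$. Together with $\sum_y\E Y(y)\le Cr^{d-1}$ and the Poincar\'e inequality, this proves the proposition.
\end{proof}

\section{The Brownian limit}\label{s:limit}

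Let $T$ translate the rings so that $\pi(0)$ moves to the origin. Since $\pi$ is a translation covariant bijection, $T$ preserves $\P$ and the event $\{0\in\cI\}$. Thus $\pi^k(0)$ has stationary increments, given $0\in\cI$.

Fix $\lambda>0$ and $\xi\in\R^d$. Put $h:=\lambda/N$ and $u:=\lambda/(\lambda+\xi\cdot A\xi/m)$, and define
\[
a_N(x):=\mathbf 1_\cI(x)\Big(\sum_{k\ge0}h(1-h)^ke^{i\xi\cdot(\pi^kx-x)/\sqrt N}-u\Big).
\]
We must show that $a_N(0)$ is asymptotically orthogonal to the past. Let $Z_N$ be a fixed finite product of factors $\exp(i\xi_j\cdot\pi^{-k_j}(0)/\sqrt N)$, where $k_j=k_j(N)\ge0$.

\begin{lem}\label{l:indep}
We have $\E[Z_Na_N(0)]\to0$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Proposition~\ref{p:good} gives $m>0$. The function $1-w_1$ is the probability that a Brownian motion with generator $m^{-1}\operatorname{div}A\nabla$ leaves the cube before an exponential time of rate $\lambda$. It is at most $Ce^{-c\sqrt\lambda}$ on $[-\frac12,\frac12]^d$. By Lemma~\ref{l:chain}, $\E[V_1(x);x\in U]$ is the probability that the orbit of $x$ meets a pinned point before leaving $\La_r$. The contribution of finite cycles to this probability vanishes for $x\in\La_{r/2}$. Averaging over these $x$, Proposition~\ref{p:hom} gives
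\[
\limsup_{r\to\infty}\P\Big(\max_{k\le r^2/\lambda}|\pi^k(0)|>2r\ \Big|\ 0\in\cI\Big)\le Ce^{-c\sqrt\lambda}.
\]
By stationarity of the increments, the processes $\pi^{\lfloor Nt\rfloor}(0)/\sqrt N$ are tight and their limit points are continuous.

Let $X$ be a limit point and let $s\ge0$. Let $Z$ be a product of factors $\exp(i\xi_j\cdot(X(s_j)-X(s)))$ with $s_j\le s$. Applying $T^{\lfloor Ns\rfloor}$ in Lemma~\ref{l:indep} gives
\[
\int_0^\infty\lambda e^{-\lambda t}\,\E\big[Ze^{i\xi\cdot(X(s+t)-X(s))}\big]\,dt=\frac{\lambda}{\lambda+\xi\cdot A\xi/m}\,\E Z
\]
for all $\lambda>0$. Inverting the Laplace transform shows that $X$ has independent Gaussian increments, with covariance $(A+A^{\mathsf T})/m$ per unit time. This matrix is positive definite, and by the symmetries of $\Z^d$ it is a multiple of the identity.

Finally, the diameter of the trajectory during one period has all moments. By stationarity, its maximum over $N$ periods is $o(\sqrt N)$ in probability. So the convergence extends to $W$.
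\end{proof}

It remains to prove Lemma~\ref{l:indep}. Let $\mathcal S_y$ be the event that $0$ and $y$ lie on distinct infinite cycles.

\begin{claim}\label{c:pair}
For each $y\ne0$ we have $\limsup_N\operatorname{Re}\E[a_N(0)\overline{a_N(y)};\mathcal S_y]\le0$.
\end{claim}

\begin{proof}
Fix a large $B$. Use the network of Section~\ref{s:hom} with $r=\lceil B\sqrt N\rceil$, and let $f(z):=e^{iB\xi\cdot z}$. On $\La_{\sqrt N}/r$ we have $w_f=uf+O(e^{-cB})$ and $w_1=1+O(e^{-cB})$.

For $x\in\La_{\sqrt N}$, apply Lemma~\ref{l:chain}(2) to the auxiliary sources at $x$ and $x+y$. Take the function equal to $f(z/r)/f(x/r)-u$ at the auxiliary sink of each $z\notin\{x,x+y\}$, and to zero at all other sinks.

At the first source, the harmonic extension vanishes if $x\notin U$. Otherwise it equals $h$ times $V_f(x)/f(x/r)-uV_1(x)$, up to a relative error controlled by $h$ and by the probability that the chain from $x$ ends at one of the two excluded sinks. By Lemma~\ref{l:chain}(1), this probability has mean at most $2h$. The same holds at the second source. By Proposition~\ref{p:hom}, the right side of the inequality, averaged over $x$ and over the exposure, is at most $h^2(Ce^{-cB}+o(1))$.

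On the left side the product vanishes unless both points are pinned, which has probability $h^2$. Condition on this. If the two points are not on distinct infinite cycles, then with probability tending to one some trajectory ends at an excluded sink. If they are, the two trajectories stop independently given $\pi$. The conditional mean of the product is then $a_N(x)\overline{a_N(x+y)}+o(1)$, up to the probability of leaving $\La_r$ first. Averaged over $x$, that probability is at most $Ce^{-cB}+o(1)$. Use translation invariance and let $B\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:indep}]
Fix $y\ne0$, a cube $Q$ containing $0$ and $y$, and a small $\tau>0$. Let $E'$ be the event that $\mathcal S_y$ holds and no edge touching $Q$ rings during $[0,\tau]$. Let $E$ be the event that $\mathcal S_y$ holds and $E_{(0\,y)}$ occurs for the site $Q\times[0,\tau]$.

Replacing the empty site by rings sampled conditionally on $E_{(0\,y)}$ replaces $\pi$ by $\pi\circ(0\,y)$. This operation sends $\P$ restricted to $E'$ to a constant multiple of $\P$ restricted to $E$. It keeps the backward orbit of $0$, and gives $0$ the forward orbit of $y$. Therefore
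\begin{equation}\label{e:swap}
\E[Z_Na_N(0)\mid E]=\E[Z_Na_N(y)\mid E']+o(1).
\end{equation}

The same operation shows that $T$ is ergodic on $\{0\in\cI\}$. Indeed, take a bounded function of the rings in a finite region. Its forward and backward averages along an infinite cycle agree almost surely, and they are unaffected by changing finitely many rings. The operation thus forces the averages along the cycles of $0$ and $y$ to agree on $E'$. Letting $\tau\to0$, they agree on $\mathcal S_y$. So all infinite cycles have the same average, and this average is constant by ergodicity under translations.

The variables $Z_Na_N(0)$ are bounded, and $\|(Z_Na_N(0))\circ T-Z_Na_N(0)\|_2\to0$. By the mean ergodic theorem, the left side of \eqref{e:swap} equals $m^{-1}\E[Z_Na_N(0)]+o(1)$. Multiplying by $\P(E')$ and letting $\tau\to0$, we get
\[
m^{-1}\P(\mathcal S_y)\,\E[Z_Na_N(0)]-\E[Z_Na_N(y);\mathcal S_y]\longrightarrow0 .
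\]

Average this over $y\in\La_R$, and let $N\to\infty$ and then $R\to\infty$. By \eqref{e:same} and the ergodic theorem, the average of $\P(\mathcal S_y)$ tends to $m^2$. Also by \eqref{e:same}, the average of the second term is bounded in absolute value by
\[
\Big\||\La_R|^{-1}\sum_{y\in\La_R}a_N(y)\Big\|_2+o(1).
\]
Expand the square of this norm. Pairs on the same cycle are negligible by \eqref{e:same}, and pairs on distinct cycles have a nonpositive limiting contribution by Claim~\ref{c:pair}. So the norm tends to zero, and hence $\E[Z_Na_N(0)]\to0$.
\end{proof}

\end{document}
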